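\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.25cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
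\newcommand{\pt}{\partial_t}
\newcommand{\vp}{\varphi}
\allowdisplaybreaks

\begin{document}

\title[Non-uniqueness from rest]{Non-uniqueness from rest for the three-dimensional conserved Navier--Stokes--Allen--Cahn equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conserved Navier--Stokes--Allen--Cahn system with a singular potential and unmatched viscosities in a bounded three-dimensional domain, without external forces. We prove that finite-energy weak solutions are not unique if the mobility is small, even when the fluid is initially at rest. For every smooth compactly supported initial velocity, an $H^1$-dense set of initial phase fields produces a continuum of solutions. On an initial time interval these solutions are strong for positive times, stay away from the pure phases and satisfy the energy identity. In a ball there is a radial datum from which the fluid may either remain at rest forever or start to move. The cause is a capillary instability of a discretely self-similar family of concentric films. It is already present at zero Reynolds number, and we establish it without computer assistance. We also show that every weak solution separates instantaneously from the pure phases, for every mobility.
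\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the uniqueness of weak solutions to a mass-conserving diffuse interface model for two incompressible fluids of equal density. In a bounded domain $\Omega\subset\R^3$, the velocity $\bv$ and the phase field $\vp$ satisfy
\begin{align}
\pt\bv+(\bv\cdot\nabla)\bv-\dv(\nu(\vp)D\bv)+\nabla\pi&=\mu\nabla\vp,\qquad \dv\bv=0,\label{NS}\\
\pt\vp+\bv\cdot\nabla\vp+\gamma(\mu-\overline\mu)&=0,\qquad \mu=-\Delta\vp+f'(\vp),\label{AC}
\end{align}
together with
\begin{equation}\label{BC}
\bv=\mathbf 0,\quad\partial_{\mathbf n}\vp=0\quad\text{on }\partial\Omega,\qquad (\bv,\vp)|_{t=0}=(\bv_0,\vp_0).
\end{equation}
Here $D\bv$ is the symmetric gradient, $\nu$ is the viscosity, $\gamma>0$ is the mobility, and a bar denotes the average over $\Omega$. The main example of a potential is the Flory--Huggins density
\[
f(s)=\frac\theta2\big((1+s)\ln(1+s)+(1-s)\ln(1-s)\big)-\frac{\theta_0}2s^2,\qquad 0<\theta<\theta_0 .
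\]

Global weak solutions were constructed by Giorgini, Grasselli and Wu \cite{GGW}. Grasselli, Hurm and Poiatti \cite{GHP}, who set $\gamma=1$, proved that weak solutions are unique in two dimensions. In three dimensions they obtained local strong solutions, a conditional weak--strong uniqueness principle, eventual separation from the pure phases, and convergence of each weak solution to one equilibrium. Whether a three-dimensional weak solution is determined by its datum is not decided there.

For constant $\vp$ the system reduces to the Navier--Stokes equations. Jia and \v Sver\'ak \cite{JS} proposed to deduce non-uniqueness of Leray--Hopf solutions from the instability of a forward self-similar flow. This was carried out with a force in \cite{ABC,ABC2}. Without a force it was carried out by Hou, Wang and Yang \cite{HWY}, with computer assistance; see \cite{CIJP,HQSZ} for subsequent constructions. These results rest on the inertial term and on a singular velocity, and they say nothing about the coupling. For nematic liquid crystals, Gong, Huang and Li \cite{GHL} obtained non-uniqueness with a sphere-valued order parameter. In \eqref{AC} the order parameter is a scalar, and for a prescribed velocity it is uniquely determined.

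We show that the capillary coupling destroys uniqueness by itself. If $\gamma$ is small, then any smooth state can be modified near one point, in the phase field only and by an arbitrarily small amount in $H^1$, so that it produces a continuum of solutions. The initial velocity may be zero. The result holds in every smooth domain and for every admissible viscosity and potential. To our knowledge, it is the first non-uniqueness theorem for a diffuse interface flow starting from rest.

The mechanism is as follows. A radial phase field exerts no force on the fluid, so it evolves by diffusion alone. We choose it to oscillate rapidly inside thin spherical films of radii $\lambda^j$, $j\in\mathbb Z$. Each film is under tension until diffusion dissolves it. If part of a film is stretched, its layers move closer together and dissolve faster. That part then loses tension and is stretched further. A film of strength $\sigma_0$ amplifies a strain by the factor $1+\sigma_0$, and its flow passes the strain to the next film with a loss of $\lambda^{-4}$. If $\sigma_0>\lambda^4$, a disturbance can arrive from arbitrarily small scales in finite time.

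The passage from a scale-invariant instability to non-uniqueness follows the philosophy of \cite{JS,ABC}. Transfer between lacunary scales also drives the construction in \cite{CP}. The instability itself is related in spirit to resistive instabilities of plasmas \cite{FKR} and to the long-wave instability of the Kolmogorov flow \cite{MS}. For the nonlinear step we use a covering argument of the type found in \cite{ZG}, which needs only the energy norm.

Section \ref{notation} fixes the notation and the assumptions, and Section \ref{main} contains the statements. The linear instability is proved in Section \ref{linear} and non-uniqueness in Section \ref{nonlinear}. Section \ref{cor} treats dense sets of data and the ball. Section \ref{sep} is devoted to the separation property.

\section{Notation and basic assumptions}\label{notation}

\begin{enumerate}[label=\textnormal{(N\arabic*)},leftmargin=*]
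\item \textbf{Function spaces.} The $L^2$ norm is denoted by $\|\cdot\|$. The spaces $\mathbf L^2_\sigma$ and $\mathbf H^1_\sigma$ are the closures in $\mathbf L^2$ and $\mathbf H^1$ of the space $\mathbf C^\infty_{c,\sigma}$ of smooth, compactly supported, solenoidal fields. We write $H^2_N(\Omega)$ for the $H^2$ functions with zero normal derivative, and $A_S$ for the Stokes operator. We regard $\dot H^1(\R^3)$ as a subspace of $L^6(\R^3)$ and set
\[
\cX=\{(\bu,\nabla\psi):\ \bu\in\mathbf L^2_\sigma(\R^3),\ \psi\in\dot H^1(\R^3)\}\subset L^2(\R^3;\R^6).
\]
\item \textbf{Radial functions.} We write $r=|x|$. On radial functions a prime stands for $\partial_r$, and $\Delta_5q=q''+4q'/r$ is the Laplacian of $\R^5$. Thus $\Delta(x_3q)=x_3\Delta_5q$ in $\R^3$. The norm of $L^2(r^4\dd r)$ is $\|\cdot\|_{(5)}$. Let $\cH$ be the completion of $C_c^\infty(0,\infty)$ in the norm
\[
\|H\|_\cH^2=\|H'\|_{(5)}^2+4\|H/r\|_{(5)}^2=\|H'+4H/r\|_{(5)}^2 .
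\]
Then $|H(r)|\le Cr^{-3/2}\|H\|_\cH$, and bounded subsets of $\cH$ are locally equicontinuous on $(0,\infty)$.
\end{enumerate}

The following assumptions hold throughout.
\begin{enumerate}[label=\textnormal{(A\arabic*)},leftmargin=*]
\item $\Omega\subset\R^3$ is a bounded domain with smooth boundary.
\item $\nu\in W^{1,\infty}(\R)$ and $\nu\ge\nu_*>0$.
\item $f(s)=F(s)-\frac{\theta_0}2s^2$ with $\theta_0>0$. Here $F\in C([-1,1])\cap C^2(-1,1)$, $F(0)=F'(0)=0$, $F''\ge\theta>0$, and $F'(s)\to\pm\infty$ as $s\to\pm1$.
\end{enumerate}
For $|m|<1$ we put $\mathcal D_m=\{\vp\in H^1(\Omega):|\vp|\le1,\ \overline\vp=m\}$. The energy is
\[
E(\bv,\vp)=\int_\Omega\Big(\frac12|\bv|^2+\frac12|\nabla\vp|^2+f(\vp)\Big)\dd x .
\]

\begin{definition}
Let $(\bv_0,\vp_0)\in\mathbf L^2_\sigma(\Omega)\times\mathcal D_m$. A global weak solution is a pair $(\bv,\vp)$ such that, on every bounded time interval,
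\[
\bv\in L^\infty(\mathbf L^2_\sigma)\cap L^2(\mathbf H^1_\sigma)\cap W^{1,4/3}((\mathbf H^1_\sigma)'),\qquad \vp\in L^\infty(H^1)\cap L^2(H^2_N)\cap H^1((H^1)'),
\]
$|\vp|<1$ a.e., $\mu\in L^2(L^2)$, and \eqref{NS}--\eqref{BC} hold weakly. We also require
\begin{equation}\label{EI}
E(\bv(t),\vp(t))+\int_s^t\!\!\int_\Omega\big(\nu(\vp)|D\bv|^2+\gamma|\mu-\overline\mu|^2\big)\le E(\bv(s),\vp(s))
\end{equation}
for $s=0$ and almost every $s>0$, and for all $t\ge s$.
\end{definition}

Every such datum has a global weak solution \cite{GGW}, \cite[Theorem 3.1]{GHP}; the value of $\gamma$ plays no role in the proof. We use this fact only to prolong solutions that have already been constructed.

\section{Main results}\label{main}

We first describe the unstable state.

\begin{theorem}[An unstable discretely self-similar state]\label{THM:lin}
There are absolute constants $c_0>0$ and $\lambda>16$, and a radial function $\Theta\in L^\infty(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ with $\Theta(\lambda x)=\Theta(x)$, for which the following holds. Let $|m|<1$ and
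\begin{equation}\label{small}
0<\gamma\le c_0\min\Big\{\frac{\nu(m)}{1+\|\nu'\|_{L^\infty}^2},\ \frac{(1-|m|)^2}{\nu(m)}\Big\},
\end{equation}
and set $\Phi(t)=\sqrt{\gamma\nu(m)}\,e^{\gamma t\Delta}\Theta$. Then $|m|+\|\Phi(0)\|_{L^\infty}<1$. Moreover, the system
\begin{equation}\label{L}
\begin{aligned}
\pt\bu-\dv(\nu(m+\Phi)D\bu)+\nabla\pi&=-\dv(\nabla\Phi\otimes\nabla\psi+\nabla\psi\otimes\nabla\Phi),\qquad\dv\bu=0,\\
\pt\psi+\bu\cdot\nabla\Phi&=\gamma\Delta\psi
\end{aligned}
\end{equation}
in $\R^3\times(0,\infty)$ has a nonzero complex solution $Z=(\bu,\nabla\psi)\in C((0,\infty);\cX)\cap L^2_{\rm loc}((0,\infty);\mathbf H^1)$ such that
\[
\lambda Z(\lambda x,\lambda^2t)=\varrho Z(x,t)\qquad\text{for some }\varrho\in\mathbb C\text{ with }|\varrho|>2 .
\]
\end{theorem}

Standard heat kernel estimates give
\begin{equation}\label{Phi}
\Phi(\lambda x,\lambda^2t)=\Phi(x,t),\qquad|\nabla^k\Phi(x,t)|\le C_k(|x|+\sqrt t)^{-k},\quad k\ge0 .
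\end{equation}
In particular, $\Phi(0)\in H^1_{\rm loc}(\R^3)$. Our main result is the following.

\begin{theorem}[Non-uniqueness of weak solutions]\label{THM:main}
Let $m$, $\gamma$ and $\Phi$ be as in Theorem \ref{THM:lin}, and let $x_0\in\Omega$. Let $\chi\in C_c^\infty(\Omega-x_0)$ be radial and equal to $1$ near the origin. Let $\bv_0\in\mathbf C^\infty_{c,\sigma}(\Omega)$, and let $\vp_*\in C^\infty(\overline\Omega)$ satisfy $\partial_{\mathbf n}\vp_*=0$ and $\vp_*(x_0)=m$. Suppose that
\[
\vp_0=\vp_*+(\chi\Phi(0))(\cdot-x_0)
\]
satisfies $\|\vp_0\|_{L^\infty}<1$. Then there are $T>0$ and a continuum of global weak solutions with datum $(\bv_0,\vp_0)$ that are pairwise distinct at time $T$. Each of them has the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item It belongs to $C([0,T];\mathbf L^2_\sigma\times H^1)$, and \eqref{EI} is an equality for all $0\le s\le t\le T$.
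\item It is strong on $(0,T]$. That is, $(\bv,\vp)\in L^2(\tau,T;\mathbf H^2\times H^3)\cap H^1(\tau,T;\mathbf L^2\times H^1)$ for every $\tau>0$. Moreover, $\|\nabla\bv(t)\|+\|\Delta\vp(t)\|\le Ct^{-1/4}$ on $(0,T]$.
\item It satisfies $\sup_{t\le T}\|\vp(t)\|_{L^\infty}<1$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Dense data and spontaneous motion]\label{COR}
Assume \eqref{small}.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item For every $\bv_0\in\mathbf C^\infty_{c,\sigma}(\Omega)$, including $\bv_0=\mathbf 0$, the conclusions of Theorem \ref{THM:main} hold for an $H^1$-dense set of $\vp_0\in\mathcal D_m$.
\item If $\Omega$ is a ball, there is a radial $\vp_0$ with the following property. The datum $(\mathbf 0,\vp_0)$ has a global weak solution with $\bv\equiv\mathbf 0$. It also has a continuum of solutions satisfying \textnormal{(i)--(iii)} in which the fluid moves and the radial symmetry is broken.
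\end{enumerate}
\end{corollary}

\begin{remark}
The two-dimensional uniqueness theorem of \cite{GHP} therefore has no three-dimensional counterpart for general coefficients. Neither the energy identity nor strict separation restores uniqueness. The dimension enters through the bound $|\nabla\Theta|\le C/|x|$, which is locally square integrable in $\R^3$ but not in $\R^2$.
\end{remark}

\begin{remark}
Condition \eqref{small} excludes the normalization in which mobility, density and interface thickness all equal one. We do not know whether non-uniqueness from rest occurs in that case. Unit mobility is allowed if $\mu=-\varepsilon\Delta\vp+\varepsilon^{-1}f'(\vp)$. Indeed, rescaling time gives \eqref{NS}--\eqref{AC} with mobility $\sqrt\varepsilon$ and viscosity $\nu/\sqrt\varepsilon$. For constant viscosity, \eqref{small} then reads $\varepsilon\le c_0\nu$ and $\nu\le c_0(1-|m|)^2$.
\end{remark}

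Our last result shows that the pure phases are never an obstruction to uniqueness. It needs no condition on $\gamma$.

\begin{theorem}[Instantaneous strict separation]\label{THM:sep}
For every $\tau>0$ there is $\delta>0$, depending only on $\tau$, $m$, $\gamma$ and $f$, such that every weak solution with $\vp_0\in\mathcal D_m$ satisfies $\|\vp(t)\|_{L^\infty}\le1-\delta$ for all $t\ge\tau$. If $\|\vp_0\|_{L^\infty}<1$, then $\sup_{t\ge0}\|\vp(t)\|_{L^\infty}<1$.
\end{theorem}

\begin{remark}
By \cite[Theorem 3.10]{GHP}, a strong solution with $\bv_0\in\mathbf H^1_\sigma$, $\vp_0\in H^2_N$ and $\|\vp_0\|_{L^\infty}<1$ coincides with every weak solution that has the same datum and satisfies $F'(\vp)\in L^4(L^4)$. Theorem \ref{THM:sep} shows that the last condition always holds. Weak--strong uniqueness is thus unconditional, and the singularity of $\vp_0$ in Theorem \ref{THM:main} cannot be dispensed with.
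\end{remark}

\section{Proof of Theorem \ref{THM:lin}: Linear instability}\label{linear}

In this section functions are complex valued, and $\DD=\{\varrho\in\mathbb C:|\varrho-3|\le1\}$. We first find a multiplier $\varrho\in\DD$ for a chain of infinitely thin films. We then show that it survives three perturbations: positive thickness, positive wavelength, and finally inertia together with variable viscosity.

An analytic family $K(\varrho)$ of compact operators, defined near $\DD$, is called \emph{resonant} if $\Id-K(\varrho)$ is injective for every $\varrho\in\partial\DD$ but not for every $\varrho\in\DD$. We need the following elementary form of the operator Rouch\'e theorem \cite{GS}.

\begin{lemma}\label{rouche}
If $K$ is resonant, then so is every analytic family $\widetilde K$ of compact operators for which $\sup_\DD\|\widetilde K-K\|$ is small enough.
\end{lemma}

\begin{proof}
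Let $B=\max_{\partial\DD}\|(\Id-K)^{-1}\|$ and suppose that $\|\widetilde K-K\|\le1/(4B)$ on $\DD$. Then $\|(\Id-\widetilde K)^{-1}\|\le2B$ on $\partial\DD$. If $\Id-\widetilde K$ were injective on $\DD$, it would be invertible there, and the maximum principle would extend this bound to $\DD$. Then $\Id-K$ would be invertible on $\DD$, a contradiction.
\end{proof}

\subsection{A scalar equation}
Let $\sigma(t)=\sigma_0e^{-t}$ with $\sigma_0=3\lambda^4$. For $y\in L^1(0,\infty)$, let $X$ solve $\ddot X=y$ with $X(0)=\dot X(0)=0$. Define
\[
\sS y=\sigma(\dot X-2X),\qquad(\sR y)(t)=\lambda^2y(\lambda^2t),\qquad\alpha=\frac1{\varrho\lambda^4},\qquad\beta=\frac\varrho\lambda,
\]
and
\[
\sA(\varrho)=\Id+\sS-\frac{\alpha\sR+\beta\sR^{-1}}{1+\lambda^{-5}} .
\]

\begin{lemma}\label{ode}
If $\lambda$ is large enough, then $\sA(\varrho)$ is injective on $L^1(0,\infty)$ for every $\varrho\in\partial\DD$, but not for every $\varrho\in\DD$.
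\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\lambda$. The operator $\sR$ is an isometry of $L^1$. The operator $\sS$ is compact, because it is bounded into $W^{1,1}$ and $|\sS y|\le\sigma(1+2t)\|y\|_1$. Since $|\alpha|+|\beta|<1$, the operator $\sA(\varrho)$ is Fredholm of index zero.

\emph{Step 1: a single film.} Put $g=y+\sS y$, $M=\int_0^\infty y$ and $\|y\|_\sigma=\int_0^\infty(1+\sigma)|y|$. Consider
\[
Q=(1+\sigma)\dot X+\sigma(2+\sigma)X .
\]
Since $\dot\sigma=-\sigma$, direct differentiation gives
\begin{equation}\label{Q}
\dot Q=(1+\sigma)g,\qquad\ddt\Big(\frac{\sigma X}{1+\sigma}\Big)+\sigma X=\frac{\sigma Q}{(1+\sigma)^2}.
\end{equation}
In particular,
\begin{equation}\label{gain}
M=Q(\infty)=\int_0^\infty(1+\sigma)g .
\end{equation}
The equation for $X$ and \eqref{Q} imply
\[
\ddt|\dot X|+\sigma|\dot X|\le|g|+2\sigma|X|,\qquad\ddt\Big(\frac{\sigma|X|}{1+\sigma}\Big)+\sigma|X|\le\frac{\sigma|Q|}{(1+\sigma)^2}.
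\]
Multiply both inequalities by a bounded nonincreasing weight $w\ge0$ and integrate. The derivative terms give nonnegative contributions. As $y=g+2\sigma X-\sigma\dot X$, we obtain
\[
\int_0^\infty w|y|\le2\int_0^\infty w|g|+4\int_0^\infty w\,\frac{\sigma|Q|}{(1+\sigma)^2}.
\]
First take $w=1+\sigma$ and use $|Q|\le\|g\|_\sigma$. Then take $w=1$, and use $|Q(t)|\le|M|+\int_t^\infty(1+\sigma)|g|$ together with $\sigma(1+\sigma)^{-2}=\ddt(1+\sigma)^{-1}$. This gives
\begin{equation}\label{two}
\|y\|_\sigma\le\big(2+4\ln(1+\sigma_0)\big)\|g\|_\sigma,\qquad\|y\|_1\le6\|g\|_1+4|M| .
\end{equation}

\emph{Step 2: the coupling.} Fix $g_*\ge0$ supported in $(0,1)$ with $\|g_*\|_\sigma=1$, so that $\|g_*\|_1\le C\lambda^{-4}$. Suppose that $\sA(\varrho)y=\tau g_*$ with $\tau\in\{0,1\}$ and $\varrho\in\DD$. Then
\[
g=\tau g_*+\frac{\alpha\sR y+\beta\sR^{-1}y}{1+\lambda^{-5}} .
\]
We have $\|\sR y\|_\sigma\le(1+\sigma_0)\|y\|_1$, and $\|\sR^{-1}y\|_\sigma\le\|y\|_\sigma$ because $\sigma$ decreases. Hence
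\[
\|g\|_1\le C\lambda^{-1}(\tau+\|y\|_1),\qquad\|g\|_\sigma\le\tau+C\|y\|_1+C\lambda^{-1}\|y\|_\sigma .
\]
For large $\lambda$, \eqref{two} now yields
\begin{equation}\label{apriori}
\|y\|_1\le C(|M|+\tau),\qquad\|y\|_\sigma\le C\ln\lambda\,(|M|+\tau).
\end{equation}
From $y=g-\sS y$ we also get $\int_\lambda^\infty|y|\le C\lambda^{-1}(|M|+\tau)$. Identity \eqref{gain} reads
\[
M=\tau+\frac1{1+\lambda^{-5}}\int_0^\infty\Big(\alpha\big(1+\sigma_0e^{-t/\lambda^2}\big)+\beta\big(1+\sigma(\lambda^2t)\big)\Big)y(t)\dd t .
\]
Here $\alpha\sigma_0=3/\varrho$, and $1-e^{-t/\lambda^2}\le\lambda^{-1}$ for $t\le\lambda$. Therefore
\begin{equation}\label{disp}
\Big|\Big(1-\frac3\varrho\Big)M-\tau\Big|\le C\,\frac{\ln\lambda}\lambda\,(|M|+\tau).
\end{equation}

On $\partial\DD$ we have $|1-3/\varrho|\ge1/4$. For $\tau=0$, \eqref{disp} gives $M=0$ there, and \eqref{apriori} gives $y=0$. Suppose now that $\sA(\varrho)$ is injective, and hence invertible, on all of $\DD$. Then $M(\varrho)=\int\sA(\varrho)^{-1}g_*$ is analytic. By \eqref{disp} with $\tau=1$, we have $|M|\le5$ on $\partial\DD$, whereas $|M(3)|\ge\lambda/(C\ln\lambda)-1$. For large $\lambda$ this contradicts the maximum principle.
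\end{proof}

From now on $\lambda>16$ is fixed as in Lemma \ref{ode}, and constants may depend on it.

\subsection{A chain of films}
Let $Y=L^2(1,\lambda^2;\cH)$. Given $\varrho\in\DD$, we extend $H\in Y$ to all $t>0$ by
\begin{equation}\label{floq}
H(\lambda r,\lambda^2t)=\varrho\lambda^{-2}H(r,t).
\end{equation}
The integral of $\|H\|_\cH^2$ over $(\lambda^{2n},\lambda^{2n+2})$ equals $(\lambda|\varrho|^2)^n\|H\|_Y^2$. Thus the extension depends analytically on $\varrho$ as an element of $L^2(0,\lambda^2;\cH)$. Set
\[
\xi=-\int_0^tH\dd s,\qquad X=\int_0^t\xi\dd s .
\]
Since $|\varrho|\ge1$, we have
\begin{equation}\label{xi}
\|\xi(t)\|_\cH\le Ct^{3/4}\|H\|_Y,\qquad\|X(t)\|_\cH\le Ct^{7/4}\|H\|_Y,\qquad0<t\le\lambda^2 .
\end{equation}
Also, $\xi(\lambda r,\lambda^2t)=\varrho\,\xi(r,t)$ and $X(\lambda r,\lambda^2t)=\varrho\lambda^2X(r,t)$.

For a finite measure $\omega\ge0$ on $[1,2]$, we define $K_\omega(\varrho):Y\to Y$ by requiring, for all real $H^*\in\cH$,
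\begin{equation}\label{Komega}
\big((K_\omega(\varrho)H)(t),H^*\big)_\cH=2\sum_{j\in\mathbb Z}\lambda^je^{-t/\lambda^{2j}}\int\big(\xi-2\lambda^{-2j}X\big)(\lambda^jr,t)\,H^*(\lambda^jr)\dd\omega(r).
\end{equation}
For $1\le t\le\lambda^2$, the $j$-th term is at most $C\lambda^{-2j}(1+\lambda^{-2j})e^{-1/\lambda^{2j}}\|H\|_Y\|H^*\|_\cH$, so the series converges. By local equicontinuity, weak convergence of the measures implies convergence of $K_\omega(\varrho)$ in operator norm, uniformly on $\DD$.

\begin{lemma}\label{chain}
Let $\omega_*=\frac52c_\lambda\sigma_0\delta_1$, where $\delta_1$ is the Dirac mass at $r=1$ and $c_\lambda=\frac{1+\lambda^{-5}}{1-\lambda^{-5}}$. Then $\Id-K_{\omega_*}(\varrho)$ is injective if and only if $\sA(\varrho)$ is injective.
\end{lemma}

\begin{proof}
Let $\Gamma(r)=\min\{r,r^{-4}\}$. An integration by parts shows that evaluation at $\lambda^j$ is represented in $\cH$ by $\frac15\lambda^{-3j}\Gamma(\cdot/\lambda^j)$. Put $y=-H(1,\cdot)$. The scaling of $\xi$ and $X$ gives
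\begin{equation}\label{series}
(K_{\omega_*}(\varrho)H)(r,t)=c_\lambda\sum_{j\in\mathbb Z}\varrho^j\lambda^{-2j}\,\Gamma(r/\lambda^j)\,(\sS y)(t/\lambda^{2j}).
\end{equation}
The right-hand side satisfies \eqref{floq}. Moreover $\sS y\in L^1$, because $\int_0^t|y|$ grows at most polynomially.

If $H=K_{\omega_*}(\varrho)H$, then setting $r=1$ in \eqref{series} gives
\begin{equation}\label{yeq}
y=-c_\lambda\Big(\Id+\sum_{n\ge1}\alpha^n\sR^n+\sum_{n\ge1}\beta^n\sR^{-n}\Big)\sS y .
\end{equation}
Hence $y\in L^1$, and $y=0$ implies $H=0$. The operator in parentheses equals $(1-\alpha\beta)(\Id-\alpha\sR)^{-1}(\Id-\beta\sR^{-1})^{-1}$, and $\alpha\beta=\lambda^{-5}$. Thus \eqref{yeq} is equivalent to $\sA(\varrho)y=0$.

Conversely, let $0\ne y\in L^1$ solve \eqref{yeq}, and define $H$ by the right-hand side of \eqref{series}. The series converges in $Y$, since $\|\Gamma(\cdot/\lambda^j)\|_\cH=\sqrt5\,\lambda^{3j/2}$, $|\sS y|\le C(1+t)e^{-t}$ and $|\varrho|<\sqrt\lambda$. By \eqref{yeq} we have $-H(1,\cdot)=y$. So $H$ is a nonzero fixed point of $K_{\omega_*}(\varrho)$.
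\end{proof}

\subsection{Oscillating films}
Given a real function $A\in C_c^\infty(1,2)$ and $h\in(0,1)$, set
\begin{equation}\label{Theta}
\Theta(x)=\sum_{j\in\mathbb Z}A(r/\lambda^j)\cos\Big(\frac r{h\lambda^j}\Big),\qquad\kappa=\frac{h^2}2,\qquad\widehat\Phi(t)=h\,e^{\kappa t\Delta}\Theta .
\end{equation}
The terms of the sum have disjoint supports. We write $\nabla\widehat\Phi=b(r,t)\,x$. Since $x_3b$ solves the heat equation, we have $\pt b=\kappa\Delta_5b$.

Consider the solenoidal fields in $\dot{\mathbf H}^1(\R^3)$ of the form $a_1(r)\be_3+a_2(r)x_3x$. They are exactly the fields
\begin{equation}\label{sector}
\bu=\Big(V+\frac r2V'\Big)\be_3-\frac{V'}{2r}\,x_3x,\qquad V(r)=-\int_r^\infty H,\quad H\in\cH .
\end{equation}
A computation gives $x\cdot\bu=x_3V$ and $\operatorname{curl}\bu=\frac12(\Delta_5V)\,x\times\be_3$. Hence $\|\nabla\bu\|^2=\frac{2\pi}3\|H\|_\cH^2$, and we identify $\bu$ with $H$. Linear operators that commute with the action of $O(3)$ preserve this class. Indeed, it consists of the fields $\mathbb M(x)\be_3$ with $\mathbb M(Rx)=R\,\mathbb M(x)R^{-1}$ for all $R\in O(3)$.

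Given $H\in Y$, extended by \eqref{floq}, we solve
\begin{equation}\label{psi}
\pt\psi-\kappa\Delta\psi=-\bu\cdot\nabla\widehat\Phi,\quad\psi(0)=0,\qquad\text{and set}\quad G=-\nabla\widehat\Phi\otimes\nabla\psi-\nabla\psi\otimes\nabla\widehat\Phi .
\end{equation}
Let $K^h(\varrho)H\in Y$ be the solution of the stationary Stokes system $-\Delta\widetilde\bu+\nabla\pi=\dv G$, for $1<t<\lambda^2$.

Hardy's inequality and $|\nabla\widehat\Phi|\le C/r$ show that $\psi$ is bounded in $L^2(0,\lambda^2;H^2)\cap H^1(0,\lambda^2;L^2)$, for fixed $h$. For $t\ge1$ we have $|\nabla\widehat\Phi|\le C/(1+r)$. By the Aubin--Lions lemma, $\bu\mapsto G$ is therefore compact into $L^2(\R^3\times(1,\lambda^2))$. By uniqueness for \eqref{psi}, $G(\lambda x,\lambda^2t)=\varrho\lambda^{-2}G(x,t)$. Consequently,
\begin{equation}\label{compact}
\{G:\ \varrho\in\DD,\ \|H\|_Y\le1\}\ \text{ is relatively compact in }L^2(\R^3\times(0,\lambda^2)).
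\end{equation}
In particular, $K^h$ is an analytic family of compact operators.

\begin{lemma}\label{homog}
Fix $A$ and let $\dd\omega=\frac12A^2r^2\dd r$. Then $K^h(\varrho)\to K_\omega(\varrho)$ in operator norm as $h\to0$, uniformly on $\DD$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $h$.

\emph{Step 1: the coefficient $b$.} We have $b(r,t)=\sum_j\lambda^{-2j}b_0(r/\lambda^j,t/\lambda^{2j})$, where
\[
b_0(t)=e^{\kappa t\Delta_5}b_*,\qquad b_*=-\frac Ar\sin\frac rh+\frac{hA'}r\cos\frac rh .
\]
Let $\mathcal L=\kappa\Delta_5+\frac12$. For $B\in C_c^\infty(1,2)$,
\[
\mathcal L\big(Be^{\pm ir/h}\big)=h\Big(\pm i\Big(B'+\frac{2B}r\Big)+\frac h2\Delta_5B\Big)e^{\pm ir/h}.
\]
So $\mathcal L^nb_*$ is supported in $[1,2]$, and its derivatives of order $k$ are $O(h^{n-k})$. Duhamel's formula gives
\[
b_0(t)=e^{-t/2}\sum_{n=0}^9\frac{t^n}{n!}\mathcal L^nb_*+\int_0^te^{-s/2}\frac{s^9}{9!}\,e^{\kappa(t-s)\Delta_5}\mathcal L^{10}b_*\dd s .
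\]
For $k\le2$, the $k$-th derivative of $e^{\kappa(t-s)\Delta_5}\mathcal L^{10}b_*$ is bounded by
\[
Ch^8\big(1+r+h\sqrt{t-s}\big)^{-5-k}\le Ch\,(1+\sqrt s)^7(1+r+\sqrt t)^{-5-k}.
\]
It follows that $|\partial_r^k(b_0-e^{-t/2}b_*)|\le Ch^{1-k}(1+r+\sqrt t)^{-5-k}$. Summing over $j$, we obtain
\begin{equation}\label{bb}
|\partial_r^kb|\le Ch^{-k}(r+\sqrt t)^{-2-k},\qquad k=0,1,2 .
\end{equation}
The same estimate and the Riemann--Lebesgue lemma give, for $t>0$ and $\eta\in C_c(0,\infty)$,
\begin{equation}\label{weak}
\begin{aligned}
\int b^2\eta\,r^4\dd r&\to\sum_j\lambda^je^{-t/\lambda^{2j}}\int\eta(\lambda^jr)\dd\omega,\\
\int h^2b'^2\eta\,r^4\dd r&\to\sum_j\lambda^{-j}e^{-t/\lambda^{2j}}\int\eta(\lambda^jr)\dd\omega .
\end{aligned}
\end{equation}

\emph{Step 2: the phase perturbation.} Let $\|H\|_Y\le1$. The solution of \eqref{psi} is $\psi=x_3q(r,t)$, where $\pt q-\kappa\Delta_5q=-bV$. Put $\Xi=-\int_0^tV$, so that $\Xi'=\xi$, and write
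\[
q=b\,\Xi+\widetilde q,\qquad\widetilde q=2\kappa b'X+\widehat q .
\]
The term $b\,\Xi$ describes the displacement of the layers. The term $2\kappa b'X$ is the first effect of the change in their spacing. Using $(\pt-\kappa\Delta_5)b'=-4\kappa b'/r^2$, we compute
\begin{align*}
(\pt-\kappa\Delta_5)\widetilde q&=2\kappa b'\xi+\kappa b\,\Delta_5\Xi,\\
(\pt-\kappa\Delta_5)\widehat q&=\kappa b\,\Delta_5\Xi+2\kappa^2\Big(\frac{4b'X}{r^2}+b''X'\Big)+\dv_{\R^5}\big(2\kappa^2b'\nabla X\big),
\end{align*}
with zero initial values. These identities are immediate for smooth $H$ supported away from $r=0$ and $t=0$. They extend by density, thanks to the bounds that follow.

By \eqref{bb} and $b'(0,t)=0$,
\[
|b|\le\frac Ct,\qquad|rb'|\le\frac C{ht},\qquad|b'|\le\frac C{ht^{3/2}},\qquad|b''|+\frac{|b'|}r\le\frac C{h^2t^2}.
\]
Recall \eqref{xi} and $\|\Delta_5\Xi\|_{(5)}=\|\xi\|_\cH$. In the equation for $\widehat q$, the terms that are not in divergence form have $\|\cdot\|_{(5)}$ norm at most $Ch^2t^{-1/4}$. The field under the divergence has norm at most $Ch^3t^{1/4}$. The energy estimate for the heat equation loses the factor $\kappa^{-1/2}$ on this last term only. Hence, for $t\le\lambda^2$,
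\begin{equation}\label{qq}
\|\widehat q(t)\|_{(5)}\le Ch^2,\qquad\|\widetilde q(t)\|_{(5)}\le Ch .
\end{equation}

\emph{Step 3: the force.} Up to a gradient,
\[
\dv G=-\Delta\psi\,\nabla\widehat\Phi+\psi\,\nabla\Delta\widehat\Phi=x_3\,(q\Delta_5b-b\Delta_5q)\,x .
\]
We test the Stokes system with the field \eqref{sector} associated with $H^*\in C_c^\infty(0,\infty)$. Since $r^4(q\Delta_5b-b\Delta_5q)=(r^4(qb'-bq'))'$, we find
\begin{align*}
\big(K^h(\varrho)H,H^*\big)_\cH&=-2\int(qb'-bq')H^*r^4\dd r\\
&=2\int\Big(b^2\xi H^*-2\widetilde q\,b'H^*-\widetilde q\,b\Big(H^{*\prime}+\frac{4H^*}r\Big)\Big)r^4\dd r .
\end{align*}
For $1\le t\le\lambda^2$, \eqref{qq} reduces this to
\[
\big(K^h(\varrho)H,H^*\big)_\cH=2\int\big(b^2\xi-2h^2b'^2X\big)H^*r^4\dd r+O(h)\|H^*\|_\cH .
\]
Let $\|H^*\|_\cH\le1$. The products $\xi H^*$ and $XH^*$ are bounded by $Cr^{-3}$ and are locally equicontinuous in $r$. By \eqref{bb}, the integrand is bounded by $Cr(1+r)^{-4}$. Thus \eqref{weak} shows that, for each $t$, the integral converges to the right-hand side of \eqref{Komega}, uniformly in $H$, $H^*$ and $\varrho$. Dominated convergence in $t$ finishes the proof.
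\end{proof}

\subsection{Completion of the proof}
Choose $A_n\in C_c^\infty(1,2)$ such that $\frac12A_n^2r^2\dd r$ converges weakly to $\omega_*$. By Lemma \ref{homog}, the corresponding operators $K_\omega$ are compact, and so is their limit $K_{\omega_*}$. By Lemmas \ref{ode} and \ref{chain}, $K_{\omega_*}$ is resonant. We apply Lemma \ref{rouche} twice, first to fix $A=A_n$ and then to fix $h$, so that $K^h$ is resonant. This determines $\Theta$.

Next let $\epsilon>0$, and let $\widetilde\nu(r,t)$ be measurable, with $\widetilde\nu(\lambda r,\lambda^2t)=\widetilde\nu(r,t)$ and $|\widetilde\nu-1|\le\frac12$. Define $\widetilde K(\varrho)$ in the same way as $K^h(\varrho)$, with the Stokes system replaced by
\begin{equation}\label{unsteady}
\epsilon\pt\widetilde\bu-\dv(2\widetilde\nu D\widetilde\bu)+\nabla\pi=\dv G,\qquad\dv\widetilde\bu=0,\qquad\widetilde\bu(0)=\mathbf 0 .
\end{equation}
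The maps $G\mapsto\nabla\widetilde\bu$ are uniformly bounded on $L^2(\R^3\times(0,\lambda^2))$. Let $\bu^0$ be the solution of the stationary system with the same $G$. If $\bu^0\in C_c^\infty(0,\lambda^2;\mathbf H^1_\sigma)$, the energy estimate gives
\[
\|\nabla(\widetilde\bu-\bu^0)\|_{L^2(L^2)}\le C\big(\sqrt\epsilon\,\|\pt\bu^0\|_{L^1(L^2)}+\|\widetilde\nu-1\|_{L^\infty}\|\nabla\bu^0\|_{L^2(L^2)}\big).
\]
By density, the solution operators converge strongly as $\epsilon+\|\widetilde\nu-1\|_{L^\infty}\to0$. By \eqref{compact}, $\widetilde K\to K^h$ in norm, uniformly on $\DD$. Hence $\widetilde K$ is resonant whenever $\epsilon+\|\widetilde\nu-1\|_{L^\infty}$ lies below an absolute constant.

A nonzero fixed point of $\widetilde K(\varrho)$ gives a solution $(\widehat\bu,\widehat\psi)$ of the coupled system \eqref{psi}, \eqref{unsteady} for all $t>0$. Indeed, by uniqueness the solution of \eqref{unsteady} obeys \eqref{floq}. The multiplier lies in the interior of $\DD$, so $|\varrho|>2$. Finally, take
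\[
\epsilon=\frac{2\gamma}{\kappa\,\nu(m)},\qquad\widetilde\nu(\cdot,t)=\frac{\nu(m+\Phi(\cdot,\kappa t/\gamma))}{\nu(m)} .
\]
Then $|\widetilde\nu-1|\le\|\nu'\|_{L^\infty}\|\Theta\|_{L^\infty}\sqrt{\gamma/\nu(m)}$. If $c_0$ is small, \eqref{small} gives the required smallness, and also $|m|+\|\Phi(0)\|_{L^\infty}<1$. The pair
\[
\bu(x,t)=\frac\gamma\kappa\,\widehat\bu\Big(x,\frac{\gamma t}\kappa\Big),\qquad\psi(x,t)=\frac{\sqrt{\gamma\nu(m)}}h\,\widehat\psi\Big(x,\frac{\gamma t}\kappa\Big)
\]
solves \eqref{L} and has the stated properties. \qed

\section{Proof of Theorem \ref{THM:main}: Non-uniqueness}\label{nonlinear}

We may assume that $x_0=0$. Constants may now depend on all the data.

\subsection{The period map}
Testing \eqref{L} with $\bu$ and $-\Delta\psi$ and using \eqref{Phi}, we get
\begin{equation}\label{linen}
\frac12\ddt\|Z\|^2+\int\nu(m+\Phi)|D\bu|^2+\gamma\|\Delta\psi\|^2=-\int\Delta\Phi\,\nabla\psi\cdot\bu\le C\int\frac{|Z|^2}{|x|^2+t}.
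\end{equation}
By the standard variational theory of parabolic problems, \eqref{L} is well posed for $t\ge1$ in the class $L^\infty_{\rm loc}(\cX)\cap L^2_{\rm loc}(\mathbf H^1)$, and its solutions are continuous in $\cX$. Define $\cM_0:\cX\to\cX$ by $\cM_0Z(1)=\lambda Z(\lambda\,\cdot,\lambda^2)$.

Suppose that $Z_k(1)\rightharpoonup0$. Then $Z_k\to0$ in $L^2(1,\lambda^2;L^2_{\rm loc})$ by the Aubin--Lions lemma. So the time integral of the right-hand side of \eqref{linen} tends to zero, and
\[
\limsup_k\|\cM_0Z_k(1)\|\le\lambda^{-1/2}\limsup_k\|Z_k(1)\| .
\]
Thus the essential norm of $\cM_0$ is at most $\lambda^{-1/2}$. In $\{|\varrho|\ge1\}$ its spectrum therefore consists of finitely many eigenvalues of finite multiplicity. By Theorem \ref{THM:lin}, one of them has modulus greater than $2$.

Fix $a\in(0,\frac12)$ so small that $\lambda^a<2$ and that $\cM=\lambda^{-a}\cM_0$ has no spectrum on the unit circle. Let $P$ be the real spectral projection of $\cM$ for $\{|\varrho|>1\}$. Its range $\mathcal U$ has finite positive dimension. There is $\varsigma\in(\lambda^{-1/2-a},1)$ such that
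\begin{equation}\label{dich}
\|\cM^n(\Id-P)\|+\|(\cM|_{\mathcal U})^{-n}\|\le C\varsigma^n,\qquad n\ge0 .
\end{equation}
We extend $P$ to $L^2(\R^3;\R^6)$ by composing it with the orthogonal projection onto $\cX$.

\subsection{Approximate problem}
Set $\phi=\vp_*+\chi\Phi+c(t)$, where $c(t)$ is chosen so that $\overline{\phi(t)}=\overline{\vp_0}$. Then $c(0)=0$, and $\dot c$ is bounded because $\ddt\int\chi\Phi=\gamma\int\Phi\Delta\chi$. By \eqref{Phi}, $\phi(t)\to\vp_0$ in $H^1$ as $t\to0$. For $0<t\le1$ we have
\begin{equation}\label{phi}
|\nabla\phi|^2+|\nabla^2\phi|\le\frac C{|x|^2+t},\qquad|\pt\phi-\gamma\Delta\phi|\le C,\qquad\|\Delta\phi\|\le Ct^{-1/4}.
\end{equation}
There is also $\delta>0$ such that $|\phi|\le1-3\delta$ for small $t$. Near the origin this follows from $|m|+\|\Phi(0)\|_{L^\infty}<1$. Elsewhere it follows from uniform convergence to $\vp_0$. Let $g$ be a bounded Lipschitz function on $\R$ that agrees with $f'$ on $[-1+\delta,1-\delta]$.

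Let $\Pi_N$ be the orthogonal projection onto the span $\mathbf V_N$ of the first $N$ Stokes eigenfunctions. We consider the semi-Galerkin system
\begin{equation}\label{gal}
\begin{aligned}
\pt\bv+\Pi_N\big((\bv\cdot\nabla)\bv-\dv(\nu(\vp)D\bv)+\Delta\vp\nabla\vp\big)&=\mathbf 0,\\
\pt\vp+\bv\cdot\nabla\vp-\gamma\Delta\vp+\gamma\big(g(\vp)-\overline{g(\vp)}\big)&=0,
\end{aligned}
\end{equation}
with $\bv(t)\in\mathbf V_N$ and $\partial_{\mathbf n}\vp=0$. Write the capillary force as $\dv(\nabla\vp\otimes\nabla\vp)$. Then \eqref{gal} is a semilinear parabolic system whose nonlinearity is locally Lipschitz from $\mathbf V_N\times H^1$ to $\mathbf V_N\times L^2$. By the energy identity it is globally well posed in $\mathbf V_N\times H^1$. It conserves $\overline\vp$.

The fields $\bv_0^N=\Pi_N\bv_0$ are bounded in $\mathbf C^1(\overline\Omega)$, since $\bv_0$ lies in the domain of every power of $A_S$. Put
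\[
\bu=\bv-\bv_0^N,\qquad\psi=\vp-\phi,\qquad z=(\bu,\nabla\psi).
\]
These satisfy
\begin{equation}\label{pert}
\begin{aligned}
\pt\bu+\Pi_N\big((\bv\cdot\nabla)\bu+(\bu\cdot\nabla)\bv_0^N-\dv(\nu(\vp)D\bu)+\Delta\psi\nabla\vp+\Delta\phi\nabla\psi\big)&=\Pi_N\dv R_1,\\
\pt\psi+\bu\cdot\nabla\vp+\bv_0^N\cdot\nabla\psi-\gamma\Delta\psi&=R_2,
\end{aligned}
\end{equation}
where
\begin{align*}
R_1&=\nu(\vp)D\bv_0^N-\bv_0^N\otimes\bv_0^N-\nabla\phi\otimes\nabla\phi+\nabla(\chi\Phi)\otimes\nabla(\chi\Phi),\\
R_2&=\gamma\Delta\phi-\pt\phi-\bv_0^N\cdot\nabla\phi-\gamma\big(g(\vp)-\overline{g(\vp)}\big).
\end{align*}
The last term of $R_1$ may be added because $\chi\Phi$ is radial, so that the divergence of this term is a gradient. It cancels the part of $\nabla\phi\otimes\nabla\phi$ that is not bounded in $L^2$. Hence $\|R_1\|+\|R_2\|\le C$.

We test \eqref{pert} with $\bu$ and $-\Delta\psi$. The two terms $\int\Delta\psi\,\bu\cdot\nabla\vp$ cancel, and the transport term in the first equation vanishes. For $t\le1$ we obtain
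\begin{equation}\label{rel}
\ddt\|z\|^2+C^{-1}\big(\|\nabla\bu\|^2+\|\Delta\psi\|^2\big)\le C\int_\Omega\frac{|z|^2}{|x|^2+t}\dd x+C,
\end{equation}
with $C$ independent of $N$ and of the solution.

\subsection{Rescaled solutions}
For $\ell\in\lambda^{-\mathbb N}$ we define
\[
Z^\ell(x,t)=\ell^{1-a}z(\ell x,\ell^2t),
\]
extended by zero outside $\ell^{-1}\Omega$. Fix a sequence $(\bw_i)\subset\mathbf C^\infty_{c,\sigma}(\R^3)$ that is dense in $\mathbf H^1_\sigma(\R^3)$. Choose $N(\ell)\ge1/\ell$ such that
\begin{equation}\label{N}
\|(\Id-\Pi_N)\bw_i(\cdot/\ell)\|_{\mathbf H^1(\Omega)}\le\ell^{10}
\end{equation}
whenever $N\ge N(\ell)$, $i\le1/\ell$ and $\bw_i(\cdot/\ell)$ is supported in $\Omega$.

\begin{lemma}\label{limit}
Let $S>1$ and $L>0$. Let $\ell_k\to0$ in $\lambda^{-\mathbb N}$ and $N_k\ge N(\ell_k)$. Consider solutions of \eqref{gal} on $[\ell_k^2,S\ell_k^2]$ with $N=N_k$ and $\overline\psi=0$, and let $Z_k$ be their rescalings by $\ell_k$. Assume that $\|Z_k(1)\|\le L$. Then, along a subsequence, $Z_k(t)\rightharpoonup Z(t)$ in $L^2$ for every $t\in[1,S]$, where $Z$ solves \eqref{L}. Moreover,
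\begin{equation}\label{LY}
\limsup_k\|Z_k(S)\|^2\le L^2+C\int_1^S\|Z(t)\|^2\frac{\dd t}t,
\end{equation}
with $C$ independent of $S$ and $L$.
\end{lemma}

\begin{proof}
Write $Z_k=(\mathbf U_k,\nabla\Psi_k)$ with $\Psi_k=\ell_k^{-a}\psi(\ell_kx,\ell_k^2t)$. Under the rescaling, \eqref{rel} keeps its form, except that the last constant becomes $C\ell_k^{1-2a}$. The inequalities $\|\nabla^2\psi\|\le C\|\Delta\psi\|$ and $\|\psi\|_{L^6}\le C\|\nabla\psi\|$ are invariant under scaling. By Gronwall's lemma, $Z_k$ is bounded in $L^\infty(L^2)\cap L^2(H^1(\ell_k^{-1}\Omega))$, and $\Psi_k$ is bounded in $L^\infty(L^6)$.

Test the rescaled system \eqref{pert} with $\bw_i$ and with a function in $C_c^\infty(\R^3)$. The following terms tend to zero in $L^1(1,S)$.
\begin{itemize}[leftmargin=*]
\item The terms quadratic in $Z_k$ carry the factor $\ell_k^a$. In divergence form they are otherwise bounded in $L^\infty(L^1)$.
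\item The terms containing $\bv_0^N$ on the left-hand side carry a positive power of $\ell_k$.
\item The rescaled $R_1$ and $R_2$ are $O(\ell_k^{1/2-a})$ in $L^2$.
\item The error caused by $\Pi_N$ is $O(\ell_k^{8-a})$ by \eqref{N}. Here we use that, before rescaling, the stresses in \eqref{gal} are bounded in $L^1(L^2)$ by the Ladyzhenskaya inequality.
\end{itemize}
Furthermore, $\phi(\ell_kx,\ell_k^2t)\to m+\Phi$ locally uniformly, together with two spatial derivatives. Since $\ell_k^a\Psi_k\to0$ in $L^\infty(L^6)$, the rescaled viscosity converges to $\nu(m+\Phi)$ boundedly and locally in measure.

The tested quantities are therefore equicontinuous in time. Along a subsequence, $Z_k(t)\rightharpoonup Z(t)\in\cX$ for every $t$, and $Z$ solves \eqref{L} in the energy class. Together with the $L^2(H^1)$ bound, this gives $Z_k\to Z$ in $L^2(1,S;L^2_{\rm loc})$. As the weight $(|x|^2+t)^{-1}$ vanishes at infinity, we can pass to the limit in the time integral of \eqref{rel}. This proves \eqref{LY}.
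\end{proof}

Consider the pairs $(\bw,\nabla\eta)$ with $\bw$ in the span of the $\bw_i$, $\eta\in C_c^\infty(\R^3)$ and $\int\eta=0$. They are dense in $\cX$. So there is a linear map $\iota$ from $\mathcal U$ to such pairs with $P\iota=\Id$.

For small $\ell$ and $N\ge N(\ell)$, replace the first component $\bw$ by $(\Pi_N\bw(\cdot/\ell))(\ell\,\cdot)$. By \eqref{N} this changes $\iota$ only slightly. After composing with a map on $\mathcal U$ close to the identity, we obtain $\iota_{\ell,N}$ with
\[
P\iota_{\ell,N}=\Id,\qquad\|\iota_{\ell,N}\|\le2\|\iota\| .
\]
Adding $\iota_{\ell,N}e$ to $Z^\ell$, for $e\in\mathcal U$, keeps $\bv\in\mathbf V_N$ and $\overline\psi=0$. It changes $\psi$ by at most $C\ell^a\|e\|$ in $L^\infty$.

Given an integer $p\ge1$, we write $\ell_j=\lambda^{-pj}$, $t_j=\ell_j^2$ and $Z_{[j]}=Z^{\ell_j}(\cdot,1)$. Thus $Z_{[j]}$ is the rescaled perturbation at time $t_j$. Let $B$ be the closed unit ball of $\mathcal U$, and put $\Lambda=(\cM|_{\mathcal U})^p$.

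\begin{lemma}\label{step}
There are $p$, $L$ and $J_0$ such that $\|\Lambda^{-1}\|\le\frac12$, $L\ge2\|\iota\|$, and the following holds for $j>J_0$ and $N\ge N(\ell_j)$. If a solution of \eqref{gal} on $[t_j,t_{j-1}]$ satisfies $\overline\psi=0$, $\|Z_{[j]}\|\le L$ and $PZ_{[j]}\in B$, then
\begin{equation}\label{cover}
\|PZ_{[j-1]}-\Lambda PZ_{[j]}\|\le1,\qquad\big(1+2\|\iota\|\|P\|\big)\|Z_{[j-1]}\|+2\|\iota\|\le L .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ solve \eqref{L} with $\|Z(1)\|\le L$ and $PZ(1)\in B$. By \eqref{linen} and \eqref{dich}, for $t\in[\lambda^{2n},\lambda^{2n+2}]$,
\[
\|Z(t)\|\le C\lambda^{n(1/2+a)}\|\cM^nZ(1)\|\le C\lambda^{n(1/2+a)}\big(\varsigma^nL+\|\cM^nP\|\big).
\]
Take $S=\lambda^{2p}$. Since $\varsigma\lambda^{1/2+a}>1$, the right-hand side of \eqref{LY} is at most $S^{1/2+a}(C_1\varsigma^pL+C_p)^2$. Here $C_1$ does not depend on $p$ or $L$, and $C_p$ does not depend on $L$. Set $C_2=1+2\|\iota\|\|P\|$. Choose first $p$ and then $L$ so that
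\[
\|\Lambda^{-1}\|\le\tfrac12,\qquad C_2C_1\varsigma^p\le\tfrac12,\qquad C_2(C_p+1)+2\|\iota\|\le\tfrac L2 .
\]

Suppose that \eqref{cover} fails along a sequence $j\to\infty$, and apply Lemma \ref{limit}. We have $Z_{[j-1]}=S^{(1-a)/2}Z^{\ell_j}(\sqrt S\,\cdot,S)$. Hence $Z_{[j]}\rightharpoonup Z(1)$ and $Z_{[j-1]}\rightharpoonup\cM^pZ(1)$ along a subsequence. As $P$ has finite rank, $PZ_{[j-1]}-\Lambda PZ_{[j]}\to0$. By \eqref{LY}, $\limsup\|Z_{[j-1]}\|\le C_1\varsigma^pL+C_p$. So both inequalities in \eqref{cover} hold for large $j$ in the subsequence, a contradiction.
\end{proof}

\subsection{Solutions with prescribed unstable component}
Fix a large $J\ge J_0$, set $T=t_J$, and fix $e_J\in B$. Let $n>J$ and $N=N_n\ge\max_{J\le j\le n}N(\ell_j)$. We abbreviate $\iota_j=\iota_{\ell_j,N}$.

Given $(e_{J+1},\dots,e_n)\in B^{n-J}$, we construct a solution of \eqref{gal} with jumps. It starts at time $t_n$ from $Z_{[n]}=\iota_ne_n$ and $\overline\psi=0$. Let $Z_{[j]}^-$ be its rescaled value on arrival at $t_j$. For $J<j<n$, we restart it from
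\[
Z_{[j]}=Z_{[j]}^-+\iota_j\big(e_j-PZ_{[j]}^-\big).
\]
By induction and the second inequality in \eqref{cover}, we have $PZ_{[j]}=e_j$ and $\|Z_{[j]}\|\le L$ for $J<j\le n$. Consider the continuous map
\[
e_j\longmapsto e_j+\Lambda^{-1}\big(e_{j-1}-PZ^-_{[j-1]}\big)=\Lambda^{-1}\Big(e_{j-1}-\big(PZ^-_{[j-1]}-\Lambda e_j\big)\Big),\qquad J<j\le n .
\]
By the first inequality in \eqref{cover}, it sends $B^{n-J}$ into itself. Brouwer's theorem provides a fixed point. At the fixed point, $PZ^-_{[j]}=e_j$ for $J\le j<n$, so all jumps vanish.

We have found a solution $(\bv_n,\vp_n)$ of \eqref{gal} on $[t_n,T]$ with $PZ_{[J]}=e_J$ and $\|Z_{[j]}\|\le L$ for $J\le j\le n$. By \eqref{rel}, for $2t_n\le t\le T$,
\begin{equation}\label{decay}
\|z_n(t)\|^2+\int_{t/2}^t\big(\|\nabla\bu_n\|^2+\|\Delta\psi_n\|^2\big)\dd s\le Ct^{1/2+a},
\end{equation}
with $C$ independent of $n$ and $J$. The maximum principle gives
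\[
\|\vp_n(t)\|_{L^\infty}\le1-3\delta+C\ell_n^a+2\gamma T\|g\|_{L^\infty}\le1-\delta
\]
if $J$ is large. In particular, $g(\vp_n)=f'(\vp_n)$.

\subsection{Higher-order estimates and passage to the limit}
We drop the index $n$ and set $y=1+\|\nabla\bv\|^2+\|\Delta\vp\|^2$. Write $A_S\bv=-\Delta\bv+\nabla\pi_S$ with $\overline{\pi_S}=0$. We use the estimate
\[
\|\pi_S\|_{L^3}\le C\|\nabla\bv\|^{1/2}\|A_S\bv\|^{1/2}
\]
from \cite[Lemma 3.1 and Remark 3.2]{GGGP}, in the same way as \cite[Section 5]{GHP}. Integration by parts gives
\[
-\int\dv(\nu(\vp)D\bv)\cdot A_S\bv=\frac12\int\nu(\vp)|A_S\bv|^2+\int\Big(\frac{\pi_S}2\nabla\nu(\vp)-D\bv\,\nabla\nu(\vp)\Big)\cdot A_S\bv .
\]
Also $\|\nabla\vp\|_{L^6}\le C\|\Delta\vp\|$, and the Gagliardo--Nirenberg and Agmon inequalities give
\begin{gather*}
\|\nabla\bv\|_{L^3}+\|\bv\|_{L^\infty}\le Cy^{1/4}\|A_S\bv\|^{1/2},\qquad\|\Delta\vp\nabla\vp\|\le Cy^{3/4}\|\nabla\Delta\vp\|^{1/2},\\
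\|(\bv\cdot\nabla)\bv\|+\|\nabla(\bv\cdot\nabla\vp)\|\le Cy^{3/4}\|A_S\bv\|^{1/2}.
\end{gather*}
We test the first equation of \eqref{gal} with $A_S\bv$, and the gradient of the second with $-\nabla\Delta\vp$. Young's inequality then yields
\begin{equation}\label{cubic}
\dot y+C^{-1}\big(\|A_S\bv\|^2+\|\nabla\Delta\vp\|^2\big)\le C_3y^3 .
\end{equation}

Let $\eta\in(0,\frac12)$ and $2t_n\le t\le T$. By \eqref{phi} and \eqref{decay}, there is $s\in((1-\eta)t,t)$ with
\[
y(s)\le C_4\big(1+\eta^{-1}T^a\big)t^{-1/2},
\]
where $C_4$ does not depend on $\eta$ or $T$. Fix $\eta$ with $2C_3\eta\le1/(8C_4^2)$, and then take $J$ so large that $T^a\le\eta$. By \eqref{cubic},
\[
y(t)^{-2}\ge y(s)^{-2}-2C_3\eta t\ge\frac t{8C_4^2}.
\]
Thus $y(t)\le Ct^{-1/2}$.

By \eqref{cubic} and \eqref{gal}, the sequence $(\bv_n,\vp_n)$ is bounded in $L^2(\tau,T;\mathbf H^2\times H^3)\cap H^1(\tau,T;\mathbf L^2\times H^1)$ for every $\tau>0$. Since $N_n\to\infty$, a subsequence converges in $C([\tau,T];\mathbf L^2\times H^1)$, for every $\tau>0$, to a strong solution $(\bv,\vp)$ of \eqref{NS}--\eqref{AC} and the boundary conditions. This solution satisfies (ii) and (iii).

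By \eqref{decay}, $(\bv(t),\vp(t))\to(\bv_0,\vp_0)$ in $\mathbf L^2\times H^1$ as $t\to0$. The energy identity holds on $[\tau,T]$ because the solution is strong, and letting $\tau\to0$ gives (i). The bound in (ii) is square integrable in time, so $(\bv,\vp)$ is a weak solution on $(0,T)$. We prolong it by any global weak solution starting from $(\bv(T),\vp(T))$.

The relation $PZ_{[J]}=e_J$ passes to the limit, with $z=(\bv-\bv_0,\nabla(\vp-\phi))$. Hence different choices of $e_J\in B$ give different values at time $T$. The proof is complete. \qed

\section{Proof of Corollary \ref{COR}}\label{cor}

(a) By the Neumann heat flow, every element of $\mathcal D_m$ is an $H^1$ limit of smooth functions $\widetilde\vp\in\mathcal D_m$ with $\partial_{\mathbf n}\widetilde\vp=0$ and $\|\widetilde\vp\|_{L^\infty}<1$. Since $\Omega$ is connected, $\widetilde\vp(x_0)=m$ at some $x_0\in\Omega$. Let $\chi_R=\chi_1(\cdot/R)$, where $0\le\chi_1\le1$ is a fixed radial cut-off. By \eqref{Phi},
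\[
\|\chi_R\Phi(0)\|_{H^1}\le CR^{1/2},\qquad c_R:=\int\chi_R\Phi(0)\dd x=O(R^3).
\]
Fix $\eta\in C_c^\infty(\Omega\setminus\{x_0\})$ with $\int\eta=1$. Take $\vp_*=\widetilde\vp-c_R\eta$ and $\chi=\chi_R$. Then $\overline{\vp_0}=m$, and $\vp_0\to\widetilde\vp$ in $H^1$ as $R\to0$. For small $R$ we also have $\|\vp_0\|_{L^\infty}<1$, because $|m|+\|\Phi(0)\|_{L^\infty}<1$. So Theorem \ref{THM:main} applies.

(b) Let $x_0$ be the centre of the ball, and take $\vp_*\equiv m$ and $0\le\chi\le1$. With $\bv=\mathbf 0$, equation \eqref{AC} is the $L^2$ gradient flow of a semiconvex functional under the mass constraint. It has a unique global solution, which satisfies the energy identity and is radial by uniqueness. For this solution $\mu\nabla\vp$ is a gradient, so $(\mathbf 0,\vp)$ is a weak solution of \eqref{NS}--\eqref{BC}.

By the same uniqueness, at most one of the solutions of Theorem \ref{THM:main} has $\bv\equiv\mathbf 0$ on $(0,T)$. If one of them has a radial phase field on $(0,T)$, then the force in \eqref{NS} is a gradient. Testing \eqref{NS} with $\bv$ then gives $\bv\equiv\mathbf 0$. Thus all but at most one of these solutions move and break the symmetry. \qed

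\section{Proof of Theorem \ref{THM:sep}: Separation from the pure phases}\label{sep}

We prove the upper bound; the lower bound is symmetric. Let
\[
s_1=\frac{1+|m|}2,\qquad c_1=\frac{s_1-|m|}{1+s_1}>0 .
\]
Since $\vp\ge-1$ and $\overline\vp=m$, the set $\{\vp(t)\le s_1\}$ has measure at least $c_1|\Omega|$. For $k\in[s_1,1)$, put $d=(F'(\vp)-F'(k))^+$. Then
\[
\overline{F'(\vp)}\le\overline d+(1-c_1)F'(k)+F'(s_1).
\]
With $c_2=F'(s_1)+2\theta_0$, it follows that
\begin{equation}\label{mean}
f'(\vp)-\overline{f'(\vp)}\ge d-\overline d+c_1F'(k)-c_2\qquad\text{on }\{\vp>k\}.
\end{equation}

Define $k_*\in(s_1,1)$ by $c_1F'(k_*)=c_2$. For $k_0\in[k_*,1)$, let $k(t)$ solve
\[
\dot k=-\gamma\big(c_1F'(k)-c_2\big),\qquad k(0)=k_0 .
\]
This function is nonincreasing and stays in $[k_*,k_0]$. We test \eqref{AC} with $(\vp-k(t))^+\in L^2(H^1)$. The transport term vanishes, because $\bv$ is solenoidal and vanishes on the boundary. By \eqref{mean},
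\[
\frac12\ddt\|(\vp-k)^+\|^2+\gamma\|\nabla(\vp-k)^+\|^2\le-\gamma\int_\Omega(d-\overline d)(\vp-k)^+\dd x\le0 .
\]
The last step is Chebyshev's integral inequality, which applies because $d$ and $(\vp-k)^+$ are both nondecreasing functions of $\vp$. Therefore
\[
\|(\vp(t)-k(t))^+\|\le\|(\vp_0-k_0)^+\| .
\]

If $\|\vp_0\|_{L^\infty}<1$, we choose $k_0\ge\|\vp_0\|_{L^\infty}$ and obtain $\vp\le k_0$ for all times. In general we let $k_0\uparrow1$, so that the right-hand side tends to zero. Near $k=1$ the speed $|\dot k|$ is bounded below by a positive constant. Hence there is $\delta>0$, depending only on $\tau$, $m$, $\gamma$ and $f$, such that $k(t)\le1-\delta$ for all $t\ge\tau$ and all $k_0$. We conclude that $\vp(t)\le1-\delta$ for $t\ge\tau$. \qed

\end{document}
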